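# Counting the symplectic capacities of convex bodies via symplectic eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haim-Kislev and Ostrover asked how many distinct normalized symplectic capacities there are on the convex bodies of $\mathbb R^{2n}$. We show that for every $n\ge2$ the answer is countably infinite. No finite list of continuous invariants determines these capacities, even near a single body on which two of them differ. The proof treats the higher capacities of a convex body as nonlinear symplectic eigenvalues and shows that, generically, arbitrarily many of them can be varied independently. We also use the optimality conditions of an extremal problem on the symplectic group to show that any two normalized capacities of a convex body differ by a factor of at most $4n$. This improves Viterbo's factor $4n^2$ and is the optimal order for linear maps.

## 1. Introduction

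Let $n\ge2$ and equip $\mathbb R^{2n}$ with the form $\omega(x,y)=x^TJy$, where
$$J=\begin{bmatrix}0&I_n\\-I_n&0\end{bmatrix}.$$
For subsets $U,U'\subset\mathbb R^{2n}$, write $U\hookrightarrow U'$ if some symplectic embedding of a neighborhood of $U$ maps $U$ into $U'$. Put $B(a)=\{\pi|x|^2\le a\}$ and $Z(a)=\{\pi(x_1^2+x_{n+1}^2)\le a\}$. A *normalized capacity* is a function $c$ from subsets of $\mathbb R^{2n}$ to $[0,\infty]$ such that

- $c(U)\le c(U')$ whenever $U\hookrightarrow U'$;
- $c(rU)=r^2c(U)$ for $r>0$;
- $c(B(1))=c(Z(1))=1$.

By the nonsqueezing theorem [12], the Gromov width $c_G(U)=\sup\{a:B(a)\hookrightarrow U\}$ and the cylindrical capacity $c_Z(U)=\inf\{a:U\hookrightarrow Z(a)\}$ are examples.

On the ellipsoid $\{x^TMx\le1\}$, every normalized capacity equals $\pi$ divided by the largest symplectic eigenvalue of $M$. It was long conjectured that they also coincide on all convex bodies. They do so on convex toric domains [14], near the ball in the $C^2$ topology [1], on certain circle-invariant domains in $\mathbb R^4$ [21], and on symmetric polar products [22]. However, Haim-Kislev and Ostrover [15] found convex bodies with $c_G<c_Z$ in every dimension $2n\ge4$. They then asked:

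> **Question** [15, Question 3]. How many distinct normalized capacities exist on the class of convex domains in $\mathbb R^{2n}$?

Following [6], a capacity counts as distinct if it is not a monotone homogeneous function of the others. In dimension four, the Ekeland–Hofer–Zehnder capacity equals $c_Z$ on convex bodies [2], and [15] observes that only two distinct capacities appear to be known there.

Related results do not decide the question. Joksimović and Ziltener [18] proved that generating sets of capacities on general symplectic manifolds must be large, but their examples are not convex bodies. Kerman and Liang [19] proved independence properties of the Gutt–Hutchings capacities. Those capacities are not normalized, and the examples are toric, whereas all normalized capacities agree on convex toric domains.

A second question is how far apart the capacities can be. Viterbo [27] proved $c_Z\le4n^2c_G$ for convex bodies, and Gluskin and Ostrover [11] asked whether the factor can be taken independent of $n$.

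A related work is the treatment of symplectic eigenvalues by Son, Absil, Gao and Stykel [25]. They work with the trace minimization principle of [5, 16] and proceed in two steps. The first-order condition makes a certain matrix skew-Hamiltonian, which identifies the critical points with eigenvector sets. Second-order information then decides which critical points can carry the extremal value. Section 3 loosely resembles this scheme, with closed characteristics in place of eigenvector pairs and their indices as the second-order information. In section 5 we use the skew-Hamiltonian condition directly.

The contributions are as follows.

(i) Every nonempty open set of convex bodies contains, for each $m$, an $m$-parameter family in which the symplectic embedding problem is solved exactly by comparing parameters (Theorem 3.5).

(ii) We answer the Question (Theorems 4.1 and 4.2).

(iii) We replace $4n^2$ by $4n$ (Theorem 5.2) and show that linear maps cannot give a better order (Proposition 5.3). This is only progress on the question of [11], which we do not settle.

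Section 2 collects notation and known results. Section 3 constructs the families in (i), and section 4 counts capacities. Section 5 treats inscribed symplectic ellipsoids, and section 6 concludes. A standard continuation lemma is proved in the appendix.

## 2. Notation and preliminaries

A *convex body* is a compact convex set with nonempty interior. The space $\mathcal K$ of convex bodies in $\mathbb R^{2n}$ carries the Hausdorff metric, and it is separable. For $X\in\mathcal K$ and $U\subset\mathbb R^{2n}$, put
$$e_X(U)=\sup\{a>0:\sqrt a\,X\hookrightarrow U\},\qquad \sup\emptyset=0 .$$

**Proposition 2.1.**

i) *Every normalized capacity satisfies $c_G\le c\le c_Z$.*

ii) *The normalized capacities form an equicontinuous family on $\mathcal K$.*

iii) *If $X\in\mathcal K$ and $0<\kappa\le c_Z(X)$, then $c_{X,\kappa}:=\max\{c_G,\kappa e_X\}$ is a normalized capacity.*

*Proof.* Part i) follows from the axioms.

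For ii), translate $K\in\mathcal K$ so that $0\in\operatorname{int}K$. Given $r>1$, all $L$ near $K$ satisfy $r^{-1}K\subset L\subset rK$. Hence $r^{-2}c(K)\le c(L)\le r^2c(K)$, and $c(K)\le c_Z(K)<\infty$.

For iii), the function $e_X$ satisfies the first two axioms. If $\sqrt aX\hookrightarrow U$, then $a\kappa\le a\,c_Z(X)\le c_Z(U)$. Thus $c_G\le c_{X,\kappa}\le c_Z$, which gives the third axiom. ∎

For $f\in C^\infty(S^{2n-1})$, let
$$X_f=\{r\theta:\theta\in S^{2n-1},\ 0\le r\le e^{f(\theta)/2}\}.$$
Then $X_f\subset X_g$ if $f\le g$, and $X_{f+\tau}=e^{\tau/2}X_f$ for constant $\tau$. The standard Liouville form on $\partial X_f$ pulls back to the contact form $\alpha_f=e^f\alpha_0$ on the sphere.

An *orbit* of $\alpha_f$ means a closed Reeb orbit, up to time shift. The iterates $\gamma^l$ of a simple orbit $\gamma$ count as different orbits. We write $A(\gamma)$ for the action (period), $\mu(\gamma)$ for the Conley–Zehnder index, and $\hat\mu(\gamma)$ for the mean index. An orbit is *nondegenerate* if its linearized return map does not have the eigenvalue $1$. The form is nondegenerate if all its orbits are. We call $X_f$ *strongly convex* if it is convex and its boundary has positive curvature.

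We use the following published results.

**Proposition 2.2.**

i) [13, Theorem 1.1] *There are numbers $0<c_1(X_f)\le c_2(X_f)\le\cdots<\infty$ that are monotone under symplectic embeddings and satisfy $c_k(rX_f)=r^2c_k(X_f)$. If $\alpha_f$ is nondegenerate, then $c_k(X_f)=A(\gamma)$ for some orbit $\gamma$ with $\mu(\gamma)=2k+n-1$.*

ii) [24] *The mean index depends continuously on the linearized flow, and $\hat\mu(\gamma^l)=l\hat\mu(\gamma)$. A nondegenerate orbit satisfies $|\mu(\gamma)-\hat\mu(\gamma)|<n-1$.*

iii) [17], see also [10] *If $X_f$ is strongly convex, every nondegenerate orbit has $\mu(\gamma)\ge n+1$.*

iv) [23, 3] *The functions $f$ for which $\alpha_f$ is nondegenerate are dense in $C^\infty(S^{2n-1})$.*

v) [15] *For each $n\ge2$, some $K\in\mathcal K$ satisfies $c_G(K)<c_Z(K)$.*

Two consequences will be needed. By i),
$$|\log c_k(X_f)-\log c_k(X_g)|\le\|f-g\|_\infty .\tag{2.1}$$
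By ii) and iii), every nondegenerate orbit on a strongly convex body satisfies
$$\hat\mu(\gamma)>2 .\tag{2.2}$$

## 3. Symplectic eigenvalues of convex bodies

For an orbit $\gamma$, define
$$\rho(\gamma)=\hat\mu(\gamma)/A(\gamma).$$
This ratio is unchanged by iteration.

### 3.1. The quadratic case revisited

This subsection is motivation only. Let $M$ be positive definite with symplectic eigenvalues $d_1,\dots,d_n$ whose pairwise ratios are irrational. The ellipsoid $\{x^TMx\le1\}$ has exactly $n$ simple orbits $\gamma_j$, one in the plane of each symplectic eigenvector pair. They satisfy
$$A(\gamma_j)=\pi/d_j,\qquad \hat\mu(\gamma_j)=2(d_1+\dots+d_n)/d_j .$$
The numbers $c_k$ are the positive integer multiples of the $\pi/d_j$ in increasing order, so they contain only $n$ independent parameters. By the trace minimization principle [25, Theorem 4.1],
$$\rho(\gamma_j)=\frac1\pi\min_{S\in\mathrm{Sp}(2n)}\operatorname{tr}(S^TMS)\qquad\text{for every }j .$$
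Thus $\rho$ is the nonlinear counterpart of the minimal trace, and on an ellipsoid all orbits share its value. We show next that this coincidence is necessary for finitely many simple orbits to account for all the $c_k$, and that it fails for generic convex bodies.

### 3.2. Generic convex bodies

**Lemma 3.1.** *Let $T>0$, and suppose that all orbits of $\alpha_f$ with action at most $T$ are nondegenerate. Then there are finitely many of them, say $\eta_1,\dots,\eta_N$. For all $g$ in a $C^\infty$-neighborhood of $f$, the following hold.*

i) *Each $\eta_i$ has a unique nearby continuation $\eta_i(g)$, which is a nondegenerate orbit of $\alpha_g$. Its action and mean index are continuous in $g$, and continuation commutes with iteration.*

ii) *Every orbit of $\alpha_g$ with action at most $T$ is one of the $\eta_i(g)$.*

iii) *If $g-f$ equals a constant $\tau$ near $\eta_i$, then $\eta_i(g)$ is a reparametrization of $\eta_i$, with action $e^\tau A(\eta_i)$ and the same mean index.*

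*Proof.* See Appendix A. ∎

Call $f$ *generic* if

(a) $\alpha_f$ is nondegenerate;

(b) different orbits have different actions;

(c) different simple orbits have different values of $\rho$.

**Lemma 3.2.** *Let $\mathcal O\subset C^\infty(S^{2n-1})$ be open, with $X_f$ strongly convex for all $f\in\mathcal O$. Then the generic functions are dense in $\mathcal O$.*

*Proof.* For a positive integer $T$, let $\mathcal O_T$ consist of those $f\in\mathcal O$ for which (a)–(c) hold among the orbits of action at most $T$. This set is open by Lemma 3.1.

To prove density, start from a nondegenerate $f\in\mathcal O$, using Proposition 2.2(iv). Let $\gamma_1,\dots,\gamma_r$ be its simple orbits of action at most $T$. They are disjoint, so we can choose smooth functions $\chi_j$ that equal $1$ near $\gamma_j$ and $0$ near the other $\gamma_i$. Put $g=f+\sum_j\tau_j\chi_j$ with $\tau\in\mathbb R^r$ small.

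By Lemma 3.1, the orbits of $\alpha_g$ with action at most $T$ belong to a fixed finite list of iterates $\gamma_j^l$. They are nondegenerate, with actions $le^{\tau_j}A(\gamma_j)$ and ratios $e^{-\tau_j}\rho(\gamma_j)$. Here $\rho(\gamma_j)>0$ by (2.2). Hence (b) and (c) can fail only when some difference $\tau_i-\tau_j$, $i\ne j$, lies in a fixed finite set. So $g\in\mathcal O_T$ for arbitrarily small $\tau$.

Baire's theorem now shows that $\bigcap_T\mathcal O_T$ is dense in $\mathcal O$. ∎

### 3.3. Orbits that carry the eigenvalues

Let $f$ be generic and $X_f$ strongly convex, and abbreviate $c_k=c_k(X_f)$. By Proposition 2.2(i) and condition (b), there are a unique simple orbit $\sigma_k$ and a unique $l_k\ge1$ such that $c_k=l_kA(\sigma_k)$. Moreover, $\mu(\sigma_k^{l_k})=2k+n-1$. We call $\sigma_k$ the *carrier* of $c_k$. Proposition 2.2(ii) gives
$$2k<\rho(\sigma_k)\,c_k=l_k\hat\mu(\sigma_k)<2k+2n-2 .\tag{3.1}$$

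The next argument is a version of the resonance argument by which Ekeland [8], Ekeland and Hofer [9] and Viterbo [26] obtained infinitely many closed characteristics generically; see also [10]. We need the conclusion for the carriers themselves.

**Proposition 3.3.** *The set $\{\sigma_k:k\ge1\}$ is infinite.*

*Proof.* Suppose that it is finite. Let $\Sigma$ be the set of carriers that occur for infinitely many $k$. Then $\sigma_k\in\Sigma$ for all $k\ge k_0$, for some $k_0$.

Assume first that $\Sigma$ has at least two elements. By (c), a unique $\sigma\in\Sigma$ minimizes $\rho$. There are infinitely many $k$ with $\sigma_k=\sigma\ne\sigma_{k+1}$. For infinitely many of these, $\sigma_{k+1}$ is the same $\sigma'\in\Sigma$. For such $k$, (3.1) yields
$$\frac{2k}{\rho(\sigma)}<c_k\le c_{k+1}<\frac{2k+2n}{\rho(\sigma')} .$$
This is impossible for large $k$, since $\rho(\sigma)<\rho(\sigma')$.

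Hence $\Sigma=\{\sigma\}$. The integers $l_k$, $k\ge k_0$, are pairwise different, because the orbits $\sigma^{l_k}$ have different indices. So for each $N$, one of $l_{k_0},\dots,l_{k_0+N}$ is at least $N+1$. By (3.1),
$$(N+1)\hat\mu(\sigma)<2(k_0+N)+2n-2 .$$
Letting $N\to\infty$ gives $\hat\mu(\sigma)\le2$, which contradicts (2.2). ∎

**Lemma 3.4.** *Fix $k$. If $g$ is sufficiently $C^\infty$-close to $f$ and $g-f$ equals a constant $\tau$ near $\sigma_k$, then $c_k(X_g)=e^\tau c_k(X_f)$.*

*Proof.* Put $a=c_k(X_f)$ and $\eta=\sigma_k^{l_k}$, and apply Lemma 3.1 with $T=a+1$. By (b), there is $\varepsilon\in(0,1/2)$ such that $\eta$ is the only orbit of $\alpha_f$ with action in $[a-2\varepsilon,a+2\varepsilon]$.

For $g$ in a small open neighborhood $\mathcal N$ of $f$, the only orbit of $\alpha_g$ with action in $[a-\varepsilon,a+\varepsilon]$ is therefore $\eta(g)$. After shrinking $\mathcal N$, the number $c_k(X_g)$ lies in this interval by (2.1). Proposition 2.2(i) then gives
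$$c_k(X_g)=A(\eta(g))$$
for every nondegenerate $g\in\mathcal N$. Both sides are continuous in $g$, so the identity holds on all of $\mathcal N$ by Proposition 2.2(iv). Now apply Lemma 3.1(iii). ∎

### 3.4. Families with a prescribed embedding order

**Theorem 3.5.** *Let $\mathcal U\subset\mathcal K$ be open and nonempty, and let $m\ge1$. There are $\delta>0$ and a continuous family of smooth strongly convex bodies $K_t\in\mathcal U$, $t\in(-\delta,\delta)^m$, such that*
$$e_{K_s}(K_t)=\min_{1\le j\le m}e^{t_j-s_j}\qquad\text{for all }s,t.\tag{3.2}$$
*Moreover, $K_s\hookrightarrow K_t$ if and only if $s_j\le t_j$ for all $j$.*

*Proof.* Smooth strongly convex bodies are dense in $\mathcal K$. After a translation, the set $\mathcal O$ of all $f$ such that $X_f$ is strongly convex and belongs to $\mathcal U$ is therefore nonempty. It is also open. Choose a generic $f\in\mathcal O$ by Lemma 3.2.

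By Proposition 3.3, there are indices $k_1,\dots,k_m$ whose carriers are different, and hence disjoint. Take a smooth partition of unity $\chi_1,\dots,\chi_m\ge0$ on $S^{2n-1}$ with $\chi_j=1$ near $\sigma_{k_j}$. Define
$$f_t=f+\sum_{j=1}^m t_j\chi_j,\qquad K_t=X_{f_t}.$$
If $\delta$ is small, then $f_t\in\mathcal O$, and Lemma 3.4 gives
$$c_{k_j}(K_t)=e^{t_j}c_{k_j}(K_0),\qquad j=1,\dots,m .$$
Consequently, $\sqrt aK_s\hookrightarrow K_t$ implies $ae^{s_j}\le e^{t_j}$ for every $j$.

Conversely, let $\tau=\min_j(t_j-s_j)$. Since the $\chi_j$ form a partition of unity, $f_s+\tau\le f_t$. Thus $e^{\tau/2}K_s\subset K_t$. These two observations prove both assertions. ∎

**Remark 3.6.** Every finite partially ordered set embeds in $\{0,1\}^m$ for some $m$. By Theorem 3.5, it is therefore realized by the relation $\hookrightarrow$ inside any nonempty open set of convex bodies.

## 4. The number of normalized capacities

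### 4.1. No finite list suffices

**Theorem 4.1.** *Let $n\ge2$ and let $\mathcal U\subset\mathcal K$ be open. Either all normalized capacities coincide on $\mathcal U$, or both of the following hold.*

i) *For every $m$, there are normalized capacities $b_1,\dots,b_m$ such that $\{(b_1(K),\dots,b_m(K)):K\in\mathcal U\}$ has nonempty interior in $\mathbb R^m$.*

ii) *For any finitely many continuous functions $\phi_1,\dots,\phi_N:\mathcal U\to\mathbb R$, there are $K,L\in\mathcal U$ and a normalized capacity $c$ such that $\phi_i(K)=\phi_i(L)$ for all $i$ and $c(K)\ne c(L)$.*

*The second alternative holds for $\mathcal U=\mathcal K$.*

*Proof.* If the capacities do not all coincide on $\mathcal U$, then $c_G<c_Z$ somewhere in $\mathcal U$. By continuity, we can shrink $\mathcal U$ and find $\kappa,\delta_0>0$ such that
$$c_G(K)<\kappa e^{-\delta_0}\quad\text{and}\quad\kappa<c_Z(K)\qquad\text{for all }K\in\mathcal U.\tag{4.1}$$
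Take the family of Theorem 3.5, with $\delta\le\delta_0$.

i) Let $s^{(j)}$ be the vector whose $j$-th entry is $\delta/2$ and whose other entries are $-\delta/2$. By (4.1) and Proposition 2.1(iii), the function
$$b_j=\max\{c_G,\ \kappa\,e_{K_{s^{(j)}}}\}$$
is a normalized capacity. Let $t\in Q:=(-\delta/2,\delta/2)^m$. For $s=s^{(j)}$, the minimum in (3.2) is attained at the index $j$, and it exceeds $e^{-\delta}$. Hence (4.1) gives
$$b_j(K_t)=\kappa e^{t_j-\delta/2},\qquad j=1,\dots,m.\tag{4.2}$$
These values fill an open subset of $\mathbb R^m$.

ii) Take $m=N+1$. By invariance of domain, the continuous map $t\mapsto(\phi_1(K_t),\dots,\phi_N(K_t))$ from $Q$ to $\mathbb R^N$ is not injective. Choose $t\ne t'$ with the same image, and an index $j$ with $t_j\ne t_j'$. By (4.2), $b_j(K_t)\ne b_j(K_{t'})$.

The last assertion is Proposition 2.2(v). ∎

Part ii) applies, for example, to any finite collection of normalized capacities together with the volume. It excludes every functional dependence, whether monotone or not.

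### 4.2. The exact count

Let $\mathcal F$ be a family of normalized capacities. A capacity $c$ is *generated* by $\mathcal F$ if
$$c(K)=F\big((b(K))_{b\in\mathcal F}\big)\qquad\text{for all }K\in\mathcal K,$$
for some nondecreasing, positively homogeneous function $F$. The family is *independent* if none of its members is generated by the others. It is *generating* if it generates every normalized capacity. Independence is the notion of distinctness used in [15].

**Theorem 4.2.** *Let $n\ge2$. The largest cardinality of an independent family and the smallest cardinality of a generating family are both countably infinite.*

*Proof.* No finite family is generating, by Theorem 4.1(ii) and Proposition 2.1(ii).

We next construct an infinite independent family. Choose $\mathcal U$ and $\kappa$ as in (4.1), and take the family of Theorem 3.5 with $m=2$ and $\delta\le\delta_0$. For $j\ge1$, put
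$$\tau_j=2^{-j}\delta,\qquad Y_j=K_{(\tau_j,-\tau_j)},\qquad b_j=c_{Y_j,\kappa}.$$
By (3.2) and (4.1), $b_i(Y_j)=\kappa e^{-|\tau_i-\tau_j|}$. With $a_j=\kappa e^{-\tau_j/2}$, it follows that
$$b_i(Y_j)\le a_j=b_i(B(a_j))\qquad\text{for all }i\ne j .$$
If $b_j$ were a nondecreasing function of the other $b_i$, we would obtain $\kappa=b_j(Y_j)\le b_j(B(a_j))=a_j$. This is false, so $\{b_j\}_{j\ge1}$ is independent.

Finally, let $\mathcal F$ be any family of normalized capacities, and let $L_1,L_2,\dots$ be dense in $\mathcal K$. The sequences $(c(L_i))_{i\ge1}$, $c\in\mathcal F$, form a subset of the separable metrizable space $\mathbb R^{\mathbb N}$. Choose a countable subfamily $\mathcal F_0$ whose sequences are dense in this subset.

By equicontinuity, every $c\in\mathcal F$ is the pointwise limit on $\mathcal K$ of a sequence from $\mathcal F_0$. The upper limit along a fixed sequence of coordinates is nondecreasing and homogeneous, so $\mathcal F_0$ generates $c$. If $\mathcal F$ is independent, this forces $\mathcal F=\mathcal F_0$. If $\mathcal F$ consists of all normalized capacities, then $\mathcal F_0$ is a countable generating family. ∎

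## 5. Largest symplectic ellipsoids

We now bound the spread of these capacities. Let $\mathbb B$ be the closed Euclidean unit ball. As in [11], define
$$c_G^{\rm lin}(K)=\sup\{\pi r^2:x_0+rS\mathbb B\subset K,\ x_0\in\mathbb R^{2n},\ S\in\mathrm{Sp}(2n)\}.$$
Let $c_Z^{\rm lin}(K)$ be the infimum, over $S\in\mathrm{Sp}(2n)$, of the area of the projection of $SK$ to the $(x_1,x_{n+1})$-plane. Then
$$c_G^{\rm lin}\le c_G\le c_Z\le c_Z^{\rm lin}.$$

The supremum defining $c_G^{\rm lin}$ is attained. Indeed, along a maximizing sequence $x_0$ and $rS$ are bounded and $r$ is bounded away from zero, and $\mathrm{Sp}(2n)$ is closed. After an affine symplectic map and a dilation, we may assume that $\mathbb B$ is a maximizer.

### 5.1. First-order conditions

The next statement is John's optimality condition [28] for the symplectic group. As in the proof of [25, Theorem 4.3], stationarity produces a symmetric skew-Hamiltonian matrix, that is, a symmetric matrix commuting with $J$.

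**Proposition 5.1.** *Suppose that $\mathbb B\subset K$ and $c_G^{\rm lin}(K)=\pi$. There are finitely many unit vectors $u_i$ and weights $w_i>0$ such that $u_i^Tx\le1$ on $K$ and*
$$\sum_iw_i=1,\qquad\sum_iw_iu_i=0,\qquad MJ=JM\quad\text{for } M:=\sum_iw_iu_iu_i^T .$$
*Moreover, the numbers $\omega_{ij}=u_i^TJu_j$ satisfy*
$$\sum_{i,j}w_iw_j\omega_{ij}^2\ge\frac1{2n}.\tag{5.1}$$

*Proof.* Let $h_K$ be the support function of $K$, and let $C=\{u:|u|=1,\ h_K(u)=1\}$. This set is compact, and it is nonempty by maximality.

The symmetric matrices split orthogonally into those that commute with $J$ and those that anticommute with $J$. Let $\mathfrak p$ be the second summand and $\Pi$ the orthogonal projection onto it. For $H\in\mathfrak p$, the matrix $e^H$ is symplectic.

We claim that $0$ lies in the convex hull of $\{(u,\Pi(uu^T)):u\in C\}$. Otherwise, separation gives $b\in\mathbb R^{2n}$ and $H\in\mathfrak p$ with $b^Tu+u^THu<0$ on $C$. On the unit sphere, the ellipsoid $\varepsilon b+e^{\varepsilon H}\mathbb B$ has support function
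$$1+\varepsilon(b^Tu+u^THu)+O(\varepsilon^2).$$
For small $\varepsilon>0$, this is less than $1\le h_K$ on a fixed neighborhood of $C$. Outside that neighborhood it is also less than $h_K$, because there $h_K-1$ has a positive lower bound. The ellipsoid thus lies in the interior of $K$ and can be enlarged, which contradicts maximality.

The claim provides the $u_i$ and $w_i$, with $\Pi(M)=0$. Since $M$ commutes with $J$ and has trace $1$,
$$\sum_{i,j}w_iw_j\omega_{ij}^2=\operatorname{tr}(MJMJ^T)=\operatorname{tr}(M^2)\ge\frac1{2n}.\qquad∎$$

### 5.2. From the multiplier to a cylinder

**Theorem 5.2.** *Every convex body $K\subset\mathbb R^{2n}$ satisfies*
$$c_Z^{\rm lin}(K)\le4n\,c_G^{\rm lin}(K).$$
*In particular, any two normalized capacities of $K$ differ by a factor of at most $4n$. If $K=-K$, then $4n$ can be replaced by $\frac4\pi\sqrt{2n}$.*

*Proof.* Normalize $K$ as in Proposition 5.1.

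We begin with an observation used in [11]. Suppose that $v^TJv'=\beta>0$, and that each of the functions $v^Tx$ and $v'^Tx$ ranges over an interval of length at most $2$ on $K$. The pair $(v,v'/\beta)$ extends to a symplectic basis. Hence some symplectic image of $K$ projects into a rectangle of area $4/\beta$, and
$$c_Z^{\rm lin}(K)\le4/\beta.\tag{5.2}$$

For $x\in K$, the numbers $s_i(x)=w_i(1-u_i^Tx)$ are nonnegative and sum to $1$. For any signs $\epsilon_i$, the vector $v=\sum_iw_i\epsilon_iu_i$ satisfies
$$v^Tx=\sum_iw_i\epsilon_i-\sum_i\epsilon_is_i(x).$$
So $v^Tx$ ranges over an interval of length at most $2$.

We choose the signs by Gaussian rounding, as in proofs of Grothendieck's inequality; see [4]. Let $\xi$ be a standard Gaussian vector, and put
$$v=\sum_iw_i\operatorname{sign}(\xi^Tu_i)\,u_i,\qquad v'=\sum_jw_j\operatorname{sign}(\xi^TJu_j)\,u_j .$$
For unit vectors $y,z$, one has $\mathbb E[\operatorname{sign}(\xi^Ty)\operatorname{sign}(\xi^Tz)]=\frac2\pi\arcsin(y^Tz)$. Using $t\arcsin t\ge t^2$ and (5.1), we get
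$$\mathbb E\,[v^TJv']=\frac2\pi\sum_{i,j}w_iw_j\,\omega_{ij}\arcsin\omega_{ij}\ge\frac1{\pi n}.$$
Some outcome therefore has $\beta\ge1/(\pi n)$, and (5.2) gives $c_Z^{\rm lin}(K)\le4\pi n=4n\,c_G^{\rm lin}(K)$.

If $K=-K$, then by convexity a maximizing ellipsoid can be centered at the origin. The normalized body is then symmetric, so $|u_i^Tx|\le1$ on $K$. By (5.1), some $\omega_{ij}$ has absolute value at least $(2n)^{-1/2}$. Apply (5.2) to $u_i$ and $\pm u_j$. ∎

### 5.3. Examples

For symmetric bodies, the order $\sqrt n$ in Theorem 5.2 is optimal. Indeed, [11] exhibits a rotated cube with $c_G^{\rm lin}\le\pi$ and $c_G\ge\sqrt{n/2}$. The general bound also has the optimal order.

**Proposition 5.3.** *Let $K=\{(q,p):q_j\ge0,\ \sum_jq_j\le1,\ 0\le p_j\le1\}$. Then*
$$c_Z^{\rm lin}(K)\ge c_G(K)\ge\frac{2n}\pi\,c_G^{\rm lin}(K).$$

*Proof.* It is known that $c_G(K)=1$; see [20, Section 4]. Suppose that $x_0+rS\mathbb B\subset K$. Let $y_1,\dots,y_{2n}$ be the columns of $S^T$. The half-widths of the ellipsoid in the coordinates $q_j$ and $p_j$ are $r|y_j|$ and $r|y_{n+j}|$.

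The constraints give $r|y_{n+j}|\le1/2$ and $r|y_j|\le(x_0)_j$. Hence $\sum_jr|y_j|\le1$. Since $S^T$ is symplectic, $|y_j||y_{n+j}|\ge y_j^TJy_{n+j}=1$. Therefore
$$nr^2\le\sum_{j=1}^n r|y_j|\cdot r|y_{n+j}|\le\frac12,$$
and $c_G^{\rm lin}(K)\le\pi/(2n)$. ∎

## 6. Conclusion

In every dimension $2n\ge4$, the number of distinct normalized capacities on convex bodies is countably infinite. On an open set of convex bodies, either they all coincide or no finite list of continuous invariants determines them. The underlying reason is that a generic convex body, unlike an ellipsoid, has infinitely many simple orbits carrying its symplectic eigenvalues. The argument does not identify the indices $k$ at which new carriers appear.

All normalized capacities of a convex body lie within a factor $4n$ of one another. We have not obtained a dimension-free factor. By Proposition 5.3, a bound of smaller order for general convex bodies cannot come from linear symplectic maps alone.

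## Appendix A. Proof of Lemma 3.1

The Reeb field of $\alpha_g$ depends continuously on $g$ in the $C^\infty$ topology and has no zeros. By a flow-box argument, the periods of its orbits have a positive lower bound that is uniform for $g$ near $f$.

A nondegenerate orbit $\gamma^l$ corresponds to a fixed point of the $l$-th iterate of a local return map along $\gamma$, and the derivative at this point does not have the eigenvalue $1$. By the implicit function theorem, the fixed point is isolated and has a unique, nondegenerate continuation for $g$ near $f$. Its period and linearized flow vary continuously, and hence so does its mean index. By uniqueness, the continuation of $\gamma^l$ is the $l$-th iterate of the continuation of $\gamma$. This proves i) for each orbit of action at most $T$.

Now let $g_\nu\to f$, and let $\eta^\nu$ be orbits of $\alpha_{g_\nu}$ with action at most $T$. After passing to a subsequence, their initial points and periods converge. The limit is an orbit $\eta$ of $\alpha_f$ with action in $(0,T]$. By local uniqueness, $\eta^\nu=\eta(g_\nu)$ for all large $\nu$ in the subsequence. Taking $g_\nu=f$ proves finiteness, and the general case proves ii).

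In the situation of iii), $\alpha_g=e^\tau\alpha_f$ near the orbit, so the Reeb field there is multiplied by $e^{-\tau}$. The period is multiplied by $e^\tau$, and the linearized flow is only reparametrized. ∎
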